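# Maximum Excess, Polymatroids, and the Generation of Finite Simple Groups by Word Values

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a non-cyclic subgroup of a free group, $F$, of finite rank. We prove that a random homomorphism from $F$ to a finite simple group, $G$, maps $H$ onto $G$ with probability tending to one as $|G|\to\infty$. Equivalently, the values of any two non-commuting words almost always generate $G$.

For finitely generated $H$, and classical groups of large dimension, $n$, over a field of size $q$, we show that the probability of failure is $q^{-\rho n+O(1)}$, uniformly in $q$. Here $\rho+1$ is the least rank of a subgroup of $F$ that contains $H$.

The exponent comes from a sharp inequality for polymatroids on graphs. We prove it with the main device in Friedman's proof of the Hanna Neumann Conjecture: a supermodular excess has a canonical maximizer, which inherits every symmetry of the problem. The inequality also gives the optimal exponent in Reiter's conjecture.

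## 1. Introduction

We have two aims in this paper. The first is to extend Friedman's "maximum excess" [F] from sheaves on graphs to polymatroids on graphs. The second is to use this extension, along with sheaves, to show that word values generate finite simple groups.

Dixon [D] proved that two random elements generate an alternating group with probability tending to one. Kantor and Lubotzky [KaL] and Liebeck and Shalev [LS1] extended this to all finite simple groups. The probability of failure is comparable to the reciprocal of the least index of a proper subgroup [LS2].

Now substitute random elements into two fixed words that do not commute. Lubotzky conjectured that the two values still generate the alternating group, and Puder recently confirmed this (see [Sh, Appendix A]). For groups of Lie type of bounded rank, the analogous statement is implicit in the work of Breuillard, Green, Guralnick, and Tao [BGGT1, BGGT2]. To our knowledge the remaining case, classical groups of unbounded rank, has been open. The difficulty is that word values are neither independent nor uniform, so the index of a subgroup does not give the probability that it contains them.

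The closest earlier work is that of Shomroni [Sh]. He introduced polymatroids on Stallings graphs, and used them to prove a conjecture of Reiter on the number of fixed points of $H$ in a random action. His bound has exponent $1$ where ours has $\rho$. He also found exact decay rates for invariant subsets and subspaces of a fixed size; for subsets this rests on a theorem of Jaikin-Zapirain (see [J] and the appendices of [Sh]).

Let us summarize our approach. Friedman maximizes a supermodular function on subspaces, and uses the fact that the largest maximizer is invariant under a Galois group. We maximize a similar function on partitions of the vertices and edges of a graph. The coarsest maximizer respects the partial symmetries given by the edges, so it defines a quotient graph. Varying a parameter, we express the Euler characteristic of any polymatroid as an integral of Euler characteristics of graphs. The partitions themselves are classical: they belong to Narayanan's principal lattice of partitions [N].

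This controls invariant subspaces of small dimension, which turn out to dominate the probability of failure. Almost all other maximal subgroups are excluded with an error of $q^{-cn^2}$. For this we use sheaves to find many vectors whose images under short words are independent, and we show that the pairings among these images are too random to come from a proper subgroup. The method of exposing a word value one vector at a time is used by Eberhard and Jezernik [EJ], and modules are used to count fixed vectors in [EPS]. Shomroni's exponent would suffice for the small subspaces if one wanted only convergence to zero; the exact rate needs our inequality.

Section 2 gives definitions and states our results. In Section 3 we study the excess of partitions. Section 4 treats fixed points and small subspaces, and Section 5 treats large invariant structures. In Sections 6 and 7 we prove the two theorems on generation, and Section 8 has some concluding remarks.

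## 2. Basic Definitions and Main Results

In this section we fix our notation and state four theorems.

### 2.1. Generation

Throughout, $F$ is the free group on a finite set, $B$, of size $r$. For a finite group, $G$, we let $\alpha\colon F\to G$ be a uniformly random homomorphism. For $H\le F$ we set
$$P_H(G)=\Pr[\alpha(H)\ne G].$$

**Theorem 2.1.** *If $H$ is not cyclic, then $P_H(G)\to0$ as $|G|\to\infty$ over the finite simple groups.*

For finitely generated $H$, the *compressed rank*, $\bar\pi(H)$, is the least rank of a subgroup of $F$ containing $H$. We write
$$\rho=\bar\pi(H)-1.$$
If $H$ is not cyclic, then $\rho\ge1$.

By a *classical group* we mean one of $\mathrm{SL}(V)$, $\mathrm{Sp}(V)$, $\mathrm{SU}(V)$, $\Omega(V)$, where $V$ has dimension $n$ over a field, $\mathbb F$, with $q$ elements. In the unitary case $q$ is a square. We omit the odd dimensional orthogonal groups in characteristic two, which are isomorphic to symplectic groups. For large $n$ a classical group is quasisimple, so it has the same value of $P_H$ as its simple quotient.

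**Theorem 2.2.** *Let $H\le F$ be finitely generated and not cyclic. There are constants $C,n_0$ such that every classical group, $G$, with $n\ge n_0$ satisfies*
$$q^{-\rho n-C}\le P_H(G)\le q^{-\rho n+C}.$$

In Sections 4–6, no constant, and no meaning of "large $n$," depends on $q$.

### 2.2. Graphs and Polymatroids

The Schreier graph of $H$ has the cosets $gH$ as vertices, with an edge labelled $b\in B$ from $gH$ to $bgH$. Words are therefore read from right to left along walks.

For finitely generated $H$, the *Stallings graph*, $\Gamma=\Gamma_H$, is the union of the base vertex, $H$, and all reduced closed walks at it. It is finite and connected, and $\chi(\Gamma)=1-\operatorname{rank}(H)$. We write $V_\Gamma$ for its vertex set and $E_b$ for its set of $b$-edges. The head and tail maps are injective on each $E_b$.

**Theorem 2.3.** *Let $H\le F$ be finitely generated, and let $s=|V_\Gamma|$. If a finite group, $G$, acts transitively on $X$, then the expected number of points fixed by $\alpha(H)$ is at most*
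$$|X^s/G|\;|X|^{-\rho}.$$

Reiter's conjecture, proved in [Sh], is this bound with $1$ in place of $\rho$, for non-cyclic $H$. Lemma 4.3 shows that $\rho$ cannot be increased.

Following [Sh], an *invariant polymatroid* on $\Gamma$ is a monotone, submodular function, $\mu$, on the subsets of $V_\Gamma$, such that $\mu(\emptyset)=0$ and
$$\mu(\operatorname{tail}E)=\mu(\operatorname{head}E)\qquad\text{for all } b\in B,\ E\subset E_b.$$
Since $\Gamma$ is connected, $\mu$ takes a single value, $\mu_0$, on singletons. We set
$$\chi(\mu)=\mu(V_\Gamma)-\sum_{b\in B}\mu(\operatorname{tail}E_b).$$

**Theorem 2.4.** *Every invariant polymatroid on $\Gamma_H$ satisfies $\chi(\mu)\le-\rho\,\mu_0$.*

## 3. Maximum Excess of Partitions

In this section we prove Theorem 2.4. Fix $\mu$ and a real number, $\lambda$.

**Definition 3.1.** The *excess* of a partition, $\mathcal P$, of a set $S\subset V_\Gamma$ is
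$$\sum_{P\in\mathcal P}\bigl(\lambda-\mu(P)\bigr).$$
The *maximum excess*, $m_S(\lambda)$, is the largest excess of a partition of $S$. A nonempty set is *tight* if its partition into one part is a maximizer.

Every part of a maximizer is tight, since otherwise we could subdivide that part. Whether $A$ is tight depends only on the values of $\mu$ on subsets of $A$.

**Lemma 3.2.** *The maximal tight subsets of $S$ form a partition, $\mathcal P_\lambda(S)$, of $S$, and this partition is a maximizer.*

*Proof.* Let $\mathcal P$ be a maximizer with the fewest parts. Its parts are tight, so it suffices to show that each tight $A\subset S$ lies in one part. Let $P_1,\dots,P_k$ be the parts that meet $A$, and let $P$ be their union. Adding the $P_i$ to $A$ one at a time, submodularity gives
$$\mu(P)\le\mu(A)+\sum_{i=1}^k\bigl(\mu(P_i)-\mu(A\cap P_i)\bigr).$$
Since $A$ is tight, we have $\lambda-\mu(A)\ge\sum_i(\lambda-\mu(A\cap P_i))$. Combining these inequalities yields
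$$\lambda-\mu(P)\ge\sum_{i=1}^k\bigl(\lambda-\mu(P_i)\bigr).$$
So merging the $P_i$ gives another maximizer, and hence $k=1$. ∎

**Lemma 3.3.** *For every $S\subset V_\Gamma$ we have*
$$\mu(S)=\int_0^{\mu_0}|\mathcal P_\lambda(S)|\,d\lambda.$$

*Proof.* The function $m_S$ is the maximum of finitely many affine functions of $\lambda$. Away from its corners, its slope is the number of parts of any maximizer.

Subadditivity gives $m_S(0)=-\mu(S)$. At $\lambda=\mu_0$ every part contributes at most zero, and singletons contribute exactly zero. Hence $m_S(\mu_0)=0$, and the lemma follows. ∎

*Proof of Theorem 2.4.* For each $b$, the $b$-edges define a bijection from $\operatorname{tail}E_b$ to $\operatorname{head}E_b$ that preserves $\mu$. It preserves tight sets, and so it carries $\mathcal P_\lambda(\operatorname{tail}E_b)$ to $\mathcal P_\lambda(\operatorname{head}E_b)$. We thus obtain one partition of $E_b$.

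The tails of any part of this partition form a tight set, so they lie in a single part of $\mathcal P_\lambda(V_\Gamma)$. The same holds for the heads. Collapsing all parts therefore gives a connected $B$-labelled graph, $\Gamma_\lambda$, that is a quotient of $\Gamma$. By Lemma 3.3,
$$\chi(\mu)=\int_0^{\mu_0}\chi(\Gamma_\lambda)\,d\lambda.$$
The labels of the closed walks at the base vertex of $\Gamma_\lambda$ form a subgroup of $F$. This subgroup contains $H$ and is generated by $1-\chi(\Gamma_\lambda)$ elements. Hence $\chi(\Gamma_\lambda)\le-\rho$ for every $\lambda$. ∎

## 4. Fixed Points and Small Subspaces

In this section we deduce Theorem 2.3, and use it to find the main term in Theorem 2.2.

### 4.1. Counting Labellings

Let $G$ act on $X$, and let $\Delta$ be a finite $B$-labelled digraph. A labelling $\mathbf x\in X^{V_\Delta}$ is *compatible* with $\alpha$ if $\alpha(b)$ takes the label of the tail of each $b$-edge to the label of its head. Let $\mathbf x_b$ be the restriction of $\mathbf x$ to the tails of the $b$-edges.

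If $\mathbf x$ is compatible with some homomorphism, then it is compatible with $\alpha$ with probability $\prod_b|G\mathbf x_b|^{-1}$. In this case the expected number of compatible labellings in the orbit $G\mathbf x$ is
$$\frac{|G\mathbf x|}{\prod_b|G\mathbf x_b|}.\tag{1}$$
The following reduction to polymatroids is due to Shomroni, building on Reiter (see [Sh]).

*Proof of Theorem 2.3.* The fixed points of $\alpha(H)$ correspond to the compatible labellings of $\Gamma_H$. Let $\mathbf x$ be compatible with some homomorphism. For $S\subset V_\Gamma$, let $G_S$ be the subgroup fixing all labels on $S$, and put $\mu(S)=\log[G:G_S]$.

We have $G_S\cap G_{S'}=G_{S\cup S'}$ and $G_SG_{S'}\subset G_{S\cap S'}$, so $\mu$ is monotone and submodular. Compatibility makes $\mu$ invariant, and $\mu_0=\log|X|$. The quantity (1) equals $e^{\chi(\mu)}$, which is at most $|X|^{-\rho}$ by Theorem 2.4. Now sum over orbits. ∎

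### 4.2. Orbits of Classical Groups

From here through Section 6, $G$ is classical and $n$ is large. Put $V'=V^*$ if $G=\mathrm{SL}(V)$, and $V'=V$ otherwise. In every case there is an invariant non-degenerate pairing $\langle\ ,\ \rangle\colon V\times V'\to\mathbb F$, linear in the first variable.

By a *vector* we mean an element of $V$ or of $V'$. In the linear case, spans and independence refer to $V\oplus V^*$. We write $G_U$ for the pointwise stabilizer of a subspace, $U$.

**Lemma 4.1.** *Let $1\le m\le n/4$.*

1. *$G$ has at most $q^{3m^2}$ orbits on $V^m$, and likewise on $(V')^m$.*
2. *Let $U$ be spanned by fewer than $m$ vectors, and let $y\in V\setminus U$. Let $\mathcal A$ be the affine space of elements of $V$ that have the same pairings as $y$ with $U\cap V'$. Then $G_Uy\subset\mathcal A$ and $|G_Uy|\ge q^{-3}|\mathcal A|$.*
3. *If an element of $V^m$ or $(V')^m$ spans a space of dimension $d$, then its orbit has between $q^{dn-4d^2}$ and $q^{dn}$ elements.*

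*Proof.* By Witt's theorem, the orbit of a tuple of at most $n/4$ vectors is determined by its linear relations and the values of the pairing and quadratic form on it. This holds for $G$ itself, since determinants and spinor norms can be corrected on a complement of dimension at least $n/2$. Part 1 follows.

In part 2, the orbit consists of those elements of $\mathcal A\setminus U$ at which the quadratic or hermitian form, if there is one, takes its value at $y$. When there is such a form, $U^\perp$ contains a hyperbolic plane. On each coset of this plane, the form takes every possible value at least $q-1$ times. So in all cases
$$|G_Uy|\ge q^{-2}|\mathcal A|-q^{n/4}\ge q^{-3}|\mathcal A|.$$
For part 3, apply part 2 successively to a basis chosen from the tuple; $V^*$ is treated symmetrically. ∎

### 4.3. The Main Term

Let $H$ be finitely generated and not cyclic.

**Lemma 4.2.** *There is a $\delta>0$ for which each of the following events has probability at most $q^{-\rho n+O(1)}$:*

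1. *$\alpha(H)$ preserves a nonzero subspace of $V$ or $V'$ of dimension at most $\delta n$;*
2. *$G=\mathrm{Sp}(V)$, $q$ is even, and $\alpha(H)$ preserves a quadratic form whose polarization is the given form.*

*Proof.* Put $C=3s^2+5\rho$ and $\delta=1/(4C)$, and let $1\le d\le\delta n$. By Lemma 4.1, each orbit of $d$-dimensional subspaces has at least $q^{dn-5d^2}$ elements, and there are at most $q^{3s^2d^2}$ orbits of $s$-tuples of such subspaces.

By Theorem 2.3, the expected number of invariant $d$-dimensional subspaces of $V$, or of $V'$, is at most $q^{-\rho dn+Cd^2}$. In our range of $d$ the exponent decreases by at least $n/2$ at each step. This proves part 1.

In part 2 the forms make up two orbits, of sizes $q^{n/2}(q^{n/2}\pm1)/2\ge q^{n-2}$. Any two of the forms differ by $\langle\,\cdot\,,u\rangle^2$ for a unique $u\in V$. Applying Lemma 4.1 to the orthogonal group of the first form in a tuple, we get $q^{O(1)}$ orbits on $s$-tuples of forms. Theorem 2.3 now gives the bound. ∎

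**Lemma 4.3.** *With probability at least $q^{-\rho n-O(1)}$, the group $\alpha(H)$ fixes a nonzero element of $V$.*

*Proof.* Choose $J\supset H$ of rank $\rho+1$; then $\bar\pi(J)=\rho+1$. Let $Z$ be the number of nonzero elements of $V$ fixed by $\alpha(J)$.

Label $\Gamma_J$ by independent vectors that span a totally singular subspace (in the linear case, by any independent elements of $V$). By Witt's theorem this labelling is compatible with some homomorphism. Then (1) and Lemma 4.1 give
$$\mathbb E Z\ge q^{n\chi(\Gamma_J)-O(1)}=q^{-\rho n-O(1)}.$$
Next apply Theorem 2.3 to $J$ and to each orbit of pairs of nonzero vectors. Each such orbit has at least $q^{n-4}$ elements, so $\mathbb EZ^2\le q^{-\rho n+O(1)}$. The lemma follows from $\Pr[Z>0]\ge(\mathbb EZ)^2/\mathbb EZ^2$. ∎

## 5. Sheaves, Twists, and Large Invariant Structures

The goal of this section is the following theorem.

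**Theorem 5.1.** *Let $K\le F$ be finitely generated and not cyclic, and let $k\ge1$ and $0<\delta\le1$. There is a $c>0$ such that, for large $n$, each of the following events has probability at most $q^{-cn^2}$.*

- **(a)** *For some irreducible $\mathbb F[K]$-module, $W$, of dimension at most $k$, the module $V\otimes W$ has a submodule whose dimension and codimension are both at least $\delta n$.*
- **(b)** *$\alpha(K)$ preserves the $\mathbb F_0$-span of a basis of $V$, for some proper subfield, $\mathbb F_0$, with $[\mathbb F:\mathbb F_0]\le k$.*
- **(c)** *$G=\mathrm{SL}(V)$, and $\alpha(K)$ preserves a non-degenerate symmetric, alternating, or hermitian form.*
- **(d)** *$\alpha|_K$ is conjugate in $\mathrm{GL}(V)$ to a given homomorphism, $\tau$. The constant $c$ does not depend on $\tau$.*

Let us outline the proof. Each event restricts certain pairings between images of suitably chosen vectors. Subsection 5.1 will allow us to choose the vectors so that their images are independent. Subsection 5.2 shows that the pairings of independent images are almost uniform.

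### 5.1. Kernels of Full Matrices

Fix a bi-invariant order on $F$. Let $\mathcal D\supset\mathbb F[F]$ be the Malcev–Neumann division ring of series with well-ordered support. We call a square matrix over $\mathbb F[F]$ *full* if it is invertible over $\mathcal D$. A *tree* will mean a finite subtree, containing $1$, of the Cayley graph with edges $g\to bg$.

**Lemma 5.2.** *Let $T\subset F$ be finite, and let $j\ge1$ and $\eta>0$. There is a $c>0$ such that, for large $n$, the following holds with probability at least $1-q^{-cn^2}$. For every full $j\times j$ matrix, $A$, with entries supported in $T$, the kernels of $\alpha(A)$ on $V^j$ and on $(V')^j$ have dimension less than $\eta n$.*

*Proof.* We may assume that $T$ is a tree. There are $q^{O(1)}$ matrices, so it suffices to treat one of them. We work in $V$, the argument for $V'$ being the same.

Let $N$ satisfy $m=jN|T|\le n/4$. Any $N$ elements of $\ker\alpha(A)$ have $jN$ coordinates in $V$. Placing these at the roots of $jN$ copies of $T$ determines a compatible labelling, $\mathbf x$.

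This labelling defines a sheaf, $\mathcal F$, on the bouquet with one vertex, $v$, and edge set $B$. Its value $\mathcal F(v)$ is the span of $\mathbf x$, and $\mathcal F(b)$ is the span of $\mathbf x_b$. The two restriction maps on the edge $b$ are the inclusion and $\alpha(b)$. Twisting by the generators of $F$ gives the differential
$$\bigoplus_b\mathcal D\otimes\mathcal F(b)\to\mathcal D\otimes\mathcal F(v),\qquad 1\otimes y\mapsto b\otimes y-1\otimes\alpha(b)y.$$

In the cokernel, the label of a vertex $g\in T$ equals $g$ times the label of its root. So the cokernel is spanned by the root labels, and each of our $N$ elements satisfies the equations given by $A$ there. Since $A$ is full, the cokernel vanishes. Hence
$$\chi(\mathcal F)=\dim\mathcal F(v)-\sum_b\dim\mathcal F(b)\le0.$$

By (1) and Lemma 4.1, each orbit that can arise contributes at most $q^{n\chi(\mathcal F)+4rm^2}$ labellings on average. Therefore
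$$\mathbb E\,|\ker\alpha(A)|^N\le q^{(3+4r)m^2}.$$
By Markov's inequality, the kernel has dimension at least $\eta n$ with probability at most $q^{(3+4r)m^2-\eta nN}$. We finish by taking $N=\lfloor\epsilon n\rfloor$ for a small enough $\epsilon>0$. ∎

### 5.2. Free Systems

Conjugating $K$ in $F$ does not affect Theorem 5.1. We may therefore assume that $\Gamma_K$ has no vertex of degree one, and that its base vertex has degree at least three.

**Lemma 5.3.** *There is an $\ell$ such that for each $D\ge1$ there is a tree, $T$, with $|T|\le\ell D$, that has distinct leaves*
$$h_1,\dots,h_D,h'_1,\dots,h'_D\in K$$
*with the following property. All the $h_a$ have the same leftmost letter, $x\in B^{\pm1}$, and no $h'_{a}$ has leftmost letter $x$.*

*Proof.* Recall that in a finite connected graph with all degrees at least two, other than a cycle, any oriented edge can be reached from any other by a reduced walk. Such walks may be taken of bounded length.

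Take a reduced walk of length $O(D)$ from the base vertex that passes through the base vertex $2D$ more times. At each of these visits there is a third direction, used neither on arrival nor on departure. Branch off in that direction, and return to the base vertex by a reduced walk of bounded length.

End $D$ of the branches with one oriented edge, and the other $D$ with a different oriented edge. These two edges carry different letters. Let $T$ consist of the labels of all initial segments of the resulting walks. ∎

A *system* consists of *roots* $v_1,\dots,v_L\in V$ and $u_1,\dots,u_L\in V'$. Its vectors are the $\alpha(g)v_i$ and $\alpha(g)u_i$, for $g\in T$. The system is *free* if these $2L|T|$ vectors are linearly independent. We call the $\alpha(h_a)v_i$ *outer* vectors, and all the others *inner* vectors.

The *matrix* of the system is the $M\times M$ matrix, where $M=LD$, with entries
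$$\langle\alpha(h_a)v_i,\ \alpha(h'_{a'})u_{i'}\rangle.$$

**Lemma 5.4.** *Assume that $2L|T|\le n/4$, and fix the roots. Conditional on the values of the inner vectors, the probability that the system is free and has a prescribed matrix is at most $q^{3M-M^2}$.*

*Proof.* To fix the inner vectors is to require that each $\alpha(b)$ take certain given vectors to given vectors. So $\alpha(x)$ is conditionally uniform on a coset of $G_U$, where $U$ is the span of the inner vectors located at heads of edges $g\to xg$ of $T$.

The $M$ vectors $\alpha(h'_{a'})u_{i'}$ are not among these spanning vectors. Indeed, $h'_{a'}$ is a leaf whose leftmost letter is not $x$.

Each outer vector is the image of an inner vector under $\alpha(x)$. Reveal the outer vectors one at a time, adding each to $U$ once it is revealed. The next one is always uniform on an orbit of $G_U$.

If the system is to be free, this orbit must lie outside $U$, and the $\alpha(h'_{a'})u_{i'}$ must be independent modulo $U$. One row of the matrix then imposes $M$ independent conditions on the affine space $\mathcal A$ of Lemma 4.1. So that row takes its prescribed value with probability at most $q^{3-M}$. Multiplying over the $M$ rows gives the lemma. ∎

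### 5.3. Proof of Theorem 5.1

Set
$$\eta=\frac{\delta}{4k},\qquad D=\left\lceil\frac{128k^2\ell}{\eta}\right\rceil,\qquad N=\left\lfloor\frac{\eta n}{4k\ell D}\right\rfloor,$$
and take $T$ from Lemma 5.3. Fix generators of $K$. Let $T^+$ be the set of products $gh$, where $g\in T$ and $h$ has length at most $k$ in these generators.

Apply Lemma 5.2 to $T^+$, $\eta$, and each $j\le k$. After discarding an event of probability $q^{-c'n^2}$, for some $c'>0$, we may assume that its conclusion holds.

*Step 1: ample sets.* Call an additive subgroup, $S$, of $V^j$ or $(V')^j$ *ample* if
$$|\alpha(\mathbf a)S|\ge q^{\eta n}$$
for every nonzero row, $\mathbf a$, of $j$ elements of $\mathbb F[F]$ supported in $T$. When $j=1$, every nonzero $\mathbf a$ is full. So in this case every $S$ with $|S|\ge q^{n/k}$ is ample.

Now let $\omega\colon K\to\mathrm{GL}_j(\mathbb F)$ be irreducible, with $j\le k$. We claim that a subspace, $S$, of dimension at least $\delta n$ that is invariant under all $\alpha(h)\otimes\omega(h)$ is ample.

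Suppose instead that $\dim\alpha(\mathbf a)S<\eta n$. Let $g_0$ be the least element in the support of $\mathbf a$, and let $\xi\in\mathbb F^j$ be its row of coefficients. By irreducibility there are $f_1,\dots,f_j\in K$, of length at most $k$ in the generators, for which the rows $\xi\,\omega(f_i)$ form a basis of $\mathbb F^j$.

Let $A$ be the matrix with rows $\mathbf a\,f_i\,\omega(f_i)$. Multiply its $i$-th row on the left by $(g_0f_i)^{-1}$. The result is an element of $\mathrm{GL}_j(\mathbb F)$ plus a matrix supported on elements greater than $1$, and so it is invertible over $\mathcal D$. Thus $A$ is full.

By the invariance of $S$, each row of $A$ maps $S$ onto $\alpha(\mathbf a)S$. Hence
$$\dim\ker\alpha(A)\ge\delta n-k\eta n\ge\eta n.$$
This contradicts the conclusion of Lemma 5.2, and the claim follows.

*Step 2: choosing a free system.* Let $S$ be ample, and let $U$ have dimension at most $\eta n/2$. For each nonzero $\mathbf a$, the proportion of $\mathbf v\in S$ with $\alpha(\mathbf a)\mathbf v\in U$ is at most $q^{-\eta n/2}$. There are $q^{O(1)}$ rows $\mathbf a$. So, for more than half of all $\mathbf v\in S$, the $j|T|$ images of the coordinates of $\mathbf v$ under $T$ are independent modulo $U$.

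We have $2Nj|T|\le\eta n/2$. Given ample sets $S\subset V^j$ and $S'\subset(V')^j$, we can therefore choose $N$ elements of each, one at a time, so that their coordinates are the roots of a free system. Here $L=Nj$ and $M=NjD$.

*Step 3: restricting the matrix.* We consider the four events in turn.

In (a), let $j=\dim W$, and let $S\subset V^j$ be the submodule. Let $S'\subset(V')^j$ be its annihilator under the sum of the $j$ pairings. Then $S'$ is invariant for the dual action on $W$ (the conjugate dual, in the unitary case). So $S$ and $S'$ are both ample.

The matrix divides into $(ND)^2$ blocks of size $j\times j$. Since $S$ and $S'$ are invariant and orthogonal, each block satisfies a nonzero linear equation determined by $W$. There are $q^{O(1)}$ choices of $W$. Hence the matrix has at most $q^{M^2-(ND)^2+O(1)}$ possible values.

In the other three cases we take $j=1$, so that $M=ND$.

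In (b), let $S$ be the invariant $\mathbb F_0$-span, and let $S'=\{u\in V':\langle S,u\rangle\subset\mathbb F_0\}$. Both are invariant, and both have at least $q^{n/k}$ elements. All entries of the matrix lie in $\mathbb F_0$, which leaves at most $kq^{M^2/2}$ values.

In (c), let $\beta$ be the invariant form. We choose $u_i=\beta(\,\cdot\,,v_i)$. This is possible because Step 2 excludes fewer than half of the choices in $V$ and fewer than half of those in $V^*$. Up to a fixed sign or conjugation, each entry of the matrix equals
$$\langle\alpha(h'_{a'})v_{i'},\ \alpha(h_a)u_i\rangle,$$
which involves only inner vectors. Given the inner vectors, the matrix has at most three values.

In (d), take $S=V$ and $S'=V'$. The matrix is determined by $\tau$, along with $N$ vectors and $N$ linear functionals. So it has at most $q^{2Nn}$ values.

*Step 4: the union bound.* In every case, given the inner vectors, the matrix lies in a specified set of size at most
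$$q^{M^2-(ND)^2/2+2Nn+O(1)}.$$
There are $q^{2Njn}$ choices of roots. By Lemma 5.4, the probability that such a free system exists is at most
$$q^{4Nkn-(ND)^2/2+O(n)}.$$
For large $n$ we have $ND\ge\eta n/(8k\ell)$, and our choice of $D$ gives $(ND)^2/2\ge8Nkn$. The exponent is thus at most $-4Nkn+O(n)$. Since $N$ grows linearly in $n$, the theorem follows. ∎

## 6. Proof of Theorem 2.2

In this section we combine the above estimates with the known structure of maximal subgroups. Lemma 4.3 gives the lower bound in Theorem 2.2, so we need only the upper bound.

By Aschbacher's theorem ([A]; see [KlL, Chapters 1 and 4]), for large $n$ every maximal subgroup, $R$, of $G$ satisfies one of the following.

1. $R$ is reducible.
2. $R$ permutes the summands of a decomposition of $V$ into $m\ge2$ subspaces of equal dimension.
3. $R$ normalizes a field, $\mathbb K\subset\operatorname{End}(V)$, of degree $m\ge2$ over $\mathbb F$.
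4. $R\le\mathrm{GL}(V_1)\otimes\mathrm{GL}(V_2)$, where $V=V_1\otimes V_2$ and $2\le m=\dim V_1\le\dim V_2$.
5. Up to scalars, $R$ preserves the span of a basis over a subfield, $\mathbb F_0$, with $[\mathbb F:\mathbb F_0]=m\ge2$.
6. $G=\mathrm{SL}(V)$, and $R$ preserves a non-degenerate symmetric, alternating, or hermitian form up to scalars.
7. $G=\mathrm{Sp}(V)$, $q$ is even, and $R$ is an orthogonal group.
8. $R$ is tensor induced, normalizes a group of symplectic type, or is almost simple modulo scalars and belongs to Aschbacher's class $\mathcal S$.

In cases 2–5 we have $|R|\le q^{n^2/m+O(n\log n)}$. In case 8 we have $|R|\le q^{O(n\log n)}$. For the class $\mathcal S$ this follows from Liebeck's bound [Li], which says that the order modulo scalars is at most $\max(q^{3n},(n+2)!)$. Moreover, $G$ has at most $n^{O(1)}\log q$ conjugacy classes of maximal subgroups [GLT].

*Subgroups of small order.* Let $c_0$ be the constant of Theorem 5.1 for $K=H$ and $k=\delta=1$. Choose an integer $k\ge2\operatorname{rank}(H)/c_0$.

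Consider the subgroups in case 8, and those in cases 2–5 with $m>k$. Up to conjugacy, the number of homomorphisms from $H$ to such subgroups is at most $q^{c_0n^2/2+O(n\log n)}$. By part (d) of Theorem 5.1, $\alpha(H)$ lies in one of these subgroups with probability at most $q^{-c_0n^2/3}$.

*The remaining subgroups.* Let $\delta\le1/k$ be as in Lemma 4.2. We apply Theorem 5.1 to finitely many groups $K$: the subgroups of $H$ of index at most $k$, and one finitely generated, non-cyclic subgroup of $[H,H]$. Suppose that $\alpha(H)\le R$.

In case 1, if the invariant subspace has dimension or codimension at most $\delta n$, then Lemma 4.2 applies to it or to its annihilator. Otherwise event (a) occurs with $W=\mathbb F$.

In case 2, with $m\le k$, the stabilizer, $K\le H$, of one summand has index at most $k$. Event (a) occurs for $K$ with $W=\mathbb F$.

In case 3, with $m\le k$, let $K\le H$ be the subgroup that centralizes $\mathbb K$; its index is at most $k$. Since $K$ is free, it has a homomorphism onto the cyclic group $\mathbb K^*$. Twisting by this homomorphism makes $W=\mathbb K$ an irreducible $\mathbb F[K]$-module. The kernel of the multiplication map $V\otimes_{\mathbb F}W\to V$ is a submodule of codimension $n$, so (a) occurs.

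In case 4, with $m\le k$, the freeness of $H$ allows us to make $V_1$ and $V_2$ into $H$-modules whose tensor product is $V$. If $V_1$ is reducible, then (a) occurs with $W=\mathbb F$. Otherwise take $W=V_1^*$. Then $V\otimes W$ contains a copy of $V_2$, of dimension $n/m$, and again (a) occurs.

In case 5, with $m\le k$, and in case 6, commutators preserve the span or the form exactly. So (b) or (c) occurs for our subgroup of $[H,H]$.

Finally, case 7 is covered by Lemma 4.2.

Adding these estimates gives
$$P_H(G)\le q^{-\rho n+O(1)}+q^{-cn^2}$$
for some $c>0$ and all large $n$. This proves Theorem 2.2. ∎

## 7. Proof of Theorem 2.1

In this section we deduce the remaining cases from known results. Passing to a subgroup, we may assume that $H$ has rank two. By Theorem 2.2 and the classification of finite simple groups, it suffices to treat alternating groups and groups of Lie type with a fixed root system.

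### 7.1. Alternating Groups

This case is Puder's theorem [Sh, Appendix A]. Here is one short derivation.

Let $\alpha\colon F\to S_n$ be uniform, acting on functions of sum zero on the set of $6$-tuples of distinct points. By [CGTV], the norm of any fixed element of $\mathbb C[F]$ in this action converges in probability to its norm in the regular representation.

For the sum of two free generators of $H$ and their inverses, the limit is $2\sqrt3<4$. So with probability tending to one, $\alpha(H)$ is $6$-transitive, and hence contains $A_n$. Now condition on $\alpha(F)\le A_n$, an event of probability $2^{-r}$.

### 7.2. Bounded Rank

We follow the lines of [BGGT2]. Write $G=[\mathbf G^\Phi,\mathbf G^\Phi]$, where $\mathbf G$ is a simple adjoint algebraic group of rank $l$ and $\Phi$ is a Steinberg endomorphism. Let $q_\Phi$ be the usual parameter, so that $|G|\asymp q_\Phi^{\dim\mathbf G}$. Constants now depend only on $H$, $F$, and the root system. We use the following results.

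1. There is a constructible family of proper closed subgroups of $\mathbf G$ with this property: any finite subgroup contained in none of them lies between $[\mathbf G^\Psi,\mathbf G^\Psi]$ and $\mathbf G^\Psi$, for some Steinberg endomorphism, $\Psi$ [LP, Theorem 0.5].
2. For $X$ in a constructible family of subvarieties of $\mathbf G^r$, we have $|X\cap G^r|=O(q_\Phi^{\dim X})$ [LP, Section 4].
3. Over an uncountable algebraically closed field, $\mathbf G$ contains a non-abelian free group whose non-abelian subgroups are all Zariski dense [BGGT1, BGL].
4. Every nontrivial word map $\mathbf G^r\to\mathbf G$ is dominant [Bo].
5. The endomorphism $\Psi$ preserves exactly $q_\Psi^l$ semisimple classes of $\mathbf G$ [St].
6. For some $\epsilon>0$, every proper subgroup of $G$ has index at least $|G|^\epsilon$ [LaS].

The set of $\alpha\in\mathbf G^r$ for which $\alpha(H)$ lies in a member of the family in item 1 is constructible, uniformly in the characteristic. We claim that it is not dense in any characteristic.

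Indeed, each member of the family lies in the zero set of a nonzero function from a fixed finite dimensional space. The existence of such a function vanishing on $\alpha(H)$ is a closed condition on $\alpha$. By item 3, this condition fails for some $\alpha$. This proves the claim, and by item 2 the set has probability $O(1/q_\Phi)$.

Outside this set, suppose that $\alpha(H)\ne G$. By items 1 and 6, we have $\alpha(H)\le\mathbf G^\Psi$ for some $\Psi$ with $q_\Psi=O(q_\Phi^{1-\epsilon})$. Up to inner automorphisms there are $O(\log q_\Phi)$ such $\Psi$.

Fix $1\ne w\in H$. By item 5, the class of the semisimple part of $\alpha(w)$ lies in a set of $O(q_\Phi^{(1-\epsilon)l}\log q_\Phi)$ classes that does not depend on $\alpha$.

By item 4, the map sending $\alpha$ to this class is dominant, with an $l$-dimensional target. So, outside a proper closed subset, its fibres have codimension $l$. Item 2 now gives
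$$P_H(G)=O\bigl(q_\Phi^{-1}+q_\Phi^{-\epsilon l}\log q_\Phi\bigr),$$
which tends to zero. This completes the proof of Theorem 2.1. ∎

## 8. Concluding Remarks

We close with a few comments on the proofs and some questions.

Theorem 2.4 uses nothing about $\mu$ beyond the polymatroid axioms and invariance. It therefore applies to dimensions of subspaces over any division ring, to transcendence degrees, and to Shannon entropy. It cannot be improved: equality holds if $\mu(S)$ is the size of the image of $S$ in $\Gamma_J$, for $J\supset H$ of least rank.

The classification of finite simple groups enters Theorem 2.2 only through the bounds on the orders and the number of maximal subgroups. Sections 3–5 do not depend on it. In particular, they show without the classification that $\alpha(H)$ is reducible with probability $q^{-\rho n+O(1)}$.

We have not found the leading constant in Theorem 2.2 for fixed $q$. By the proof of Theorem 2.4, the labellings that attain the bound are those for which almost every $\Gamma_\lambda$ has Euler characteristic $-\rho$. This suggests that the constant is governed by the overgroups of $H$ of least rank.

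Finally, our proof gives no spectral gap. It would be interesting to know whether the values of two non-commuting words define expanding Cayley graphs of classical groups of large rank.
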